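\documentclass{amsart}

\usepackage{amsmath,amsthm,amssymb,enumerate,microtype}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}

\theoremstyle{definition}
\newtheorem{dff}[thm]{Definition}
\newtheorem{xmp}[thm]{Example}

\newcommand{\mcal}[1]{\mathcal{#1}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Fbar}{\overline{\mathbb{F}}}
\newcommand{\Ubar}{\overline{U}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\Zex}{Z_{\mathrm{ExCGPT}}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Endo}{End}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\FPdim}{FPdim}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\tr}{tr}

\title{Adams Operations and Cyclotomicity for Finite Tensor Categories and Their Drinfeld Centers}
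\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct Adams operations on the Grothendieck ring of an arbitrary braided finite tensor category. These are ring endomorphisms lifting the Frobenius map, one for each prime outside a finite set. The category need not be semisimple, and the algebraically closed ground field may have any characteristic. Applying the construction to Drinfeld centers gives the main theorem: all Frobenius-Perron dimensions in all finite tensor categories are cyclotomic integers. We also show that the Hilbert series of a finite-dimensional graded Hopf algebra is a constant times a product of cyclotomic polynomials, which covers finite-dimensional Nichols algebras over groups. For chromatic categories we obtain a cabling identity and a cyclotomic formula of Verlinde type. The proofs rest on a uniform good reduction theorem for the covers of configuration spaces defined by a braided category. We use it to compare two rotations of order $p$ by reducing their fixed configurations modulo $p$.
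\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

The identification of the Turaev-Viro theory of a spherical fusion category with the Reshetikhin-Turaev theory of its Drinfeld center \cite{TV} has an arithmetic counterpart. The Galois symmetry of the $S$-matrix, found by de Boer and Goeree \cite{dBG} and by Coste and Gannon \cite{CG}, forces the characters of a modular fusion ring to take cyclotomic values. Etingof, Nikshych, and Ostrik \cite[Theorem 8.51]{ENO} carried this back from the center to any complex fusion category. In particular, the Frobenius-Perron dimensions in such a category are cyclotomic integers. This is a basic obstruction in the classification of fusion categories and subfactors \cite{CMS}.

The topological half of this picture now has a non-semisimple version. Bridges, Cui, and Geer \cite{BCG}, extending work of Reina \cite{Reina}, proved that the chromatic spherical invariant of $\mcal C$ is the renormalized Reshetikhin-Turaev invariant \cite{DGGPR} of $\mcal Z(\mcal C)$. The arithmetic half does not carry over by the classical argument, since the $S$-matrix no longer diagonalizes the fusion rules. In positive characteristic there is a second obstacle: the entries of the $S$-matrix lie in the ground field, whereas Frobenius-Perron dimensions are real numbers. The lifting theory of \cite[Section 9]{ENO} treats fusion categories of nonzero global dimension. Substitutes for modular data in the non-semisimple case are studied in \cite{GR,CKWZ}, and \cite{Schopieray} is recent work on Galois actions in the semisimple case. We know of no earlier cyclotomicity theorem for general finite tensor categories, even over $\C$, or for general fusion categories in positive characteristic.

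Our main result, Theorem \ref{thm:main}, is that every object of every finite tensor category over an algebraically closed field has cyclotomic Frobenius-Perron dimension. For braided categories all characters of the Grothendieck ring are cyclotomic (Theorem \ref{thm:braided}). For fusion categories in any characteristic, all irreducible representations of the Grothendieck ring are defined over a cyclotomic field (Theorem \ref{thm:fusion}). The role of the $S$-matrix is taken by the Adams operations of Theorem \ref{thm:adams}. Section \ref{Chromatic_Sec} gives consequences for the invariants of \cite{BCG,DGGPR}.

The same operations prove Theorem \ref{thm:hilbert}: all roots of the Hilbert series of a finite-dimensional graded Hopf algebra are roots of unity. For Nichols algebras this had been observed in the known examples, and factorizations of the Hilbert series have been used to organize their classification \cite{GHV,HLV,LL}. We know of no earlier general proof.

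The formula for the operation $\psi^p$ is classical. It is the trace of a rotation of order $p$ on $X^{\otimes p}$, as in the work of Atiyah \cite{Atiyah} and Benson \cite{Benson}, the cabling formula of Rosso and Jones \cite{RJ}, and the indicators of Ng and Schauenburg \cite{NS}. The difficulty in a braided category is multiplicativity. The rotation of $(X\otimes Y)^{\otimes p}$ turns two concentric $p$-gons, while the rotation of $X^{\otimes p}\otimes Y^{\otimes p}$ turns two distant ones, and these braids are not conjugate. However, the two configurations have the same stable reduction modulo $p$. To use this, we need the cover of configuration space defined by the category to have good reduction at $p$, although its degree may be divisible by $p$. Theorem \ref{thm:goodreduction} provides this for all numbers of points at once, outside a single finite set of primes.

Several ingredients come from elsewhere. The induction in Theorem \ref{thm:goodreduction} follows Grothendieck's principle that the tower of moduli spaces is controlled by its levels of dimension one and two \cite{Esquisse}. Good reduction of Hurwitz spaces \cite{Fulton} is a precursor of its statement. The degeneration of the $p$-th roots of unity to the additive group $\F_p$ is the one studied in \cite{SOS}, and it is used for power operations in \cite{Lonergan}. The passage from Frobenius lifts to abelian number fields is the argument of Borger and de Smit \cite{BdS}.

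\section{Braided Categories and Braid Quotients}
\label{Braided_Sec}

\subsection{Conventions}

Throughout, $\Bbbk$ is an algebraically closed field. Finite tensor categories are as in \cite{EGNO}; no pivotal structure or unimodularity is assumed. By a \emph{braided abelian category} we mean an essentially small $\Bbbk$-linear abelian braided monoidal category whose tensor product is bilinear and exact in each variable. We write $\Gr(\mcal B)$ for the Grothendieck ring of $\mcal B$, with relations given by short exact sequences. It is commutative when $\mcal B$ is braided. A \emph{cyclotomic integer} is an algebraic integer lying in a field generated over $\Q$ by a root of unity.

\subsection{Braid quotients}

Let $B_n$ be the braid group with generators $\sigma_1,\dots,\sigma_{n-1}$, and let $P_n$ be the pure braid group. Put $\delta_n=\sigma_1\cdots\sigma_{n-1}$, so that $\tau_n=\delta_n^n$ is the central full twist. We write $\beta\otimes\beta'$ for the juxtaposition of two braids, and $\beta^{(2)}\in B_{2n}$ for the result of doubling every strand of $\beta\in B_n$.

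For $\beta\in P_b$ and $\alpha\in P_a$, let $\beta\circ_i\alpha\in P_{a+b-1}$ be obtained by replacing the $i$-th strand of $\beta$ with a thin copy of $\alpha$. This defines a homomorphism $P_b\times P_a\to P_{a+b-1}$, and
\begin{equation}\label{eq:twist}
\tau_b\circ_i\tau_a=\tau_{a+b-1}.
\end{equation}

\begin{dff}
Let $\mcal B$ be a braided abelian category. Let $K_n\subseteq P_n$ consist of the pure braids acting as the identity on $X_1\otimes\cdots\otimes X_n$ for all objects $X_1,\dots,X_n$. It is normal in $B_n$, and we call $Q_n=B_n/K_n$ the $n$-th \emph{braid quotient} of $\mcal B$.

We say that $\mcal B$ has \emph{finite monodromy} if every $Q_n$ is finite. In that case $N$ denotes the order of $\sigma_1^2$ in $Q_2$. A prime $p$ is \emph{good} for $\mcal B$ if $p\nmid |Q_4|$ and $p\neq\operatorname{char}\Bbbk$.
\end{dff}

Two braids with the same image in $Q_n$ induce the same morphism on any tensor product of $n$ objects.

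\begin{lem}\label{lem:quotients}
Suppose that $\mcal B$ has finite monodromy.
\begin{enumerate}
\item If $\beta\in K_b$ and $\alpha\in K_a$, then $\beta\circ_i\alpha\in K_{a+b-1}$ and $\beta^{(2)}\in K_{2b}$.
\item The full twist on any number of consecutive strands has order dividing $N$ in $Q_n$.
\item A good prime is at least $5$, and it divides neither $N$ nor $|Q_n|$ for $n\leq 4$.
\end{enumerate}
\end{lem}

\begin{proof}
Replacing a strand by parallel strands amounts to coloring it by a tensor product. This gives (1).

The braid $\tau_a$ is a product of commuting braids $y_2,\dots,y_a$, where $y_j$ acts as the double braiding of $X_1\otimes\cdots\otimes X_{j-1}$ with $X_j$. Each $y_j^N$ acts trivially, which gives (2).

Coloring extra strands by $\one$ shows that $Q_n$ embeds in $Q_4$ for $n\leq4$. Also $Q_4$ surjects onto the symmetric group $S_4$. This gives (3).
\end{proof}

\begin{lem}\label{lem:finite}
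A braided abelian category over $\Fbar_\ell$ which is finite as an abelian category has finite monodromy.
\end{lem}

\begin{proof}
Let $G$ be a projective generator. Every object is a quotient of a sum of copies of $G$. By naturality and exactness, a pure braid acting trivially on $G^{\otimes n}$ therefore lies in $K_n$. Thus $P_n/K_n$ is a finitely generated group of units in the finite-dimensional algebra $\Endo(G^{\otimes n})$. It embeds in a matrix group over a finite subfield of $\Fbar_\ell$, so it is finite.
\end{proof}

We will use the following consequence of Sylow's theorem several times.

\begin{lem}\label{lem:sylow}
Let $g$ be an element of prime order $p$ in a group, normalizing a finite subgroup $A$ of order prime to $p$. Then every element $g'\in Ag$ of order $p$ is conjugate to $g$ by an element of $A$.
\end{lem}

\begin{proof}
The groups $\langle g\rangle$ and $\langle g'\rangle$ are Sylow subgroups of $A\rtimes\langle g\rangle$, so $a\langle g\rangle a^{-1}=\langle g'\rangle$ for some $a\in A$. The elements $aga^{-1}$ and $g'$ of $\langle g'\rangle$ agree modulo $A$, and hence are equal.
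\end{proof}

\subsection{Specialization}

\begin{lem}\label{lem:specialize}
Let $\mcal B$ be a braided finite tensor category over $\Bbbk$. There are a prime $\ell$ and a braided abelian category $\mcal B'$ over $\Fbar_\ell$, finite as an abelian category, such that $\Gr(\mcal B')\cong\Gr(\mcal B)$ as rings.
\end{lem}

\begin{proof}
Write $\mcal B=A\text{-mod}$, where $A=\bigoplus_i\Bbbk e_i\oplus J$ is a basic algebra with primitive orthogonal idempotents $e_i$ and radical $J$. The simple modules $L_i$ are one-dimensional, and the multiplicity of $L_i$ in a module $X$ is $\dim e_iX$. By exactness, the tensor product has the form
\[X\otimes Y=M\otimes_{A\otimes_\Bbbk A}(X\otimes_\Bbbk Y),\]
where $M$ is a finite-dimensional $(A,A\otimes_\Bbbk A)$-bimodule which is projective as a right module. The associator, unitors, and braiding are isomorphisms between bimodules built from $M$, $A$, and $\one$. Their axioms are equalities of bimodule maps.

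Choose bases of $J$, $M$, and $\one$. Let $R\subset\Bbbk$ be a finitely generated subring containing all structure constants, together with the coefficients of maps exhibiting $M$ as a summand of a free right module. We obtain forms $A_R$, $M_R$, $\one_R$, and $L_{i,R}$ over $R$. The iterated tensor products built from them are finitely generated projective $R$-modules, and their formation commutes with base change. After adjoining finitely many elements to $R$, the constraints and their inverses are defined over $R$. The axioms hold over $R$ because they hold over $\Bbbk$.

The residue field at a maximal ideal of $R$ is finite, so there is a homomorphism $R\to\Fbar_\ell$. Let $\mcal B'$ be the category of finite-dimensional modules over $A_R\otimes_R\Fbar_\ell$, with the induced structure. The image of $J_R$ spans a nilpotent ideal, so the simple objects of $\mcal B'$ are the reductions of the $L_{i,R}$. In both categories, the multiplicity of $L_m$ in $L_i\otimes L_j$ is the rank of the projective $R$-module $e_m(L_{i,R}\otimes L_{j,R})$.
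\end{proof}

\section{Geometric Preliminaries}
\label{Geometry_Sec}

In this section we fix an integer $N\geq1$ and a prime $p\nmid 2N$. The prime $p$ will be the residue characteristic of our schemes, and is unrelated to the characteristic of $\Bbbk$.

\subsection{Points on a line}

For $n\geq2$, let $U_n$ be the space of configurations $(z_1,\dots,z_n)$ of distinct points on the affine line, modulo affine transformations. Adding the point $\infty$ identifies $U_n$ with $M_{0,n+1}$. Let $\Ubar_n$ be its compactification by stable curves. We recall the following standard facts \cite{Knudsen,Kapranov}.

The scheme $\Ubar_n$ is smooth and projective over $\Z$, of relative dimension $n-2$. Its boundary is a relative simple normal crossings divisor. The components $D_I$ are indexed by subsets $I\subset\{1,\dots,n\}$ with $2\leq |I|\leq n-1$; along $D_I$ the points indexed by $I$ collide. Two components meet only if their index sets are nested or disjoint.

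Put $a=|I|$ and $b=n-a+1$. There is a forgetful map $\Ubar_n\to\Ubar_a$ which keeps the points in $I$. There is another, $\Ubar_n\to\Ubar_b$, which keeps the points outside $I$ and one chosen point in $I$. Together they identify $D_I$ with $\Ubar_a\times\Ubar_b$.

Over any field, $\Ubar_n$ is an iterated blowup of $\mathbb P^{n-2}$ along intersections of the hyperplanes $z_i=z_j$. It follows that the boundary is the support of an effective ample divisor. Indeed, take a relatively ample combination of exceptional divisors and add a large multiple of the total transform of these hyperplanes.

Finally, $\pi_1(U_n(\C))=P_n/\langle\tau_n\rangle$. After renumbering so that $I$ is consecutive, a loop in a punctured tubular neighborhood of $U_a\times U_b\subset D_I$ is represented by a braid $\beta\circ_i\alpha$. Its images under the two forgetful maps are represented by $\alpha$ and $\beta$. A meridian of $D_I$ is represented by the full twist $\tau_I=1\circ_i\tau_a$.

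\subsection{Covers with good reduction}

Let $W$ be the ring of Witt vectors of $\Fbar_p$. We identify an algebraic closure of its fraction field with $\C$. For a proper $W$-scheme $Z$, write $Z_0$ for its special fiber and $Z_\C$ for its complex fiber. The valuative criterion gives a reduction map $Z(\C)\to Z(\Fbar_p)$.

A \emph{cover} will mean a finite \'etale morphism. A cover of $Z_\C$ has \emph{good reduction} if it is the complex fiber of a cover of $Z$. We use four results of Grothendieck.

\begin{enumerate}[(G1)]
\item If $Z$ is proper over $W$, then restriction is an equivalence from covers of $Z$ to covers of $Z_0$ \cite[X.2.1]{SGA1}.
\item If $Z$ is connected, smooth, and proper over $W$, then $Z_\C$ is connected, and $\pi_1(Z_\C)\to\pi_1(Z)$ is surjective and induces an isomorphism on maximal prime-to-$p$ quotients \cite[X.2.4, X.3.9]{SGA1}.
\item Covers satisfy effective descent along finite surjective morphisms of noetherian schemes \cite[IX.4.7]{SGA1}.
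\item Let $Y$ be a smooth projective variety of dimension at least $3$ over an algebraically closed field, and let $E$ be the support of an effective ample divisor. Then restriction is an equivalence from covers of $Y$ to covers of $E$ \cite[XII.3.5]{SGA2}.
\end{enumerate}

For $Z$ smooth and proper over $W$, the statement (G2) has three consequences. First, passing from covers of $Z$ to covers of $Z_\C$ is fully faithful. Second, a cover whose monodromy groups have order prime to $p$ has good reduction. Third, good reduction may be checked after pulling back along a surjective cover $Z'\to Z$. For the last point, note that good reduction means that the kernel of $\pi_1(Z_\C)\to\pi_1(Z)$ acts trivially on the fiber, and this property passes to quotients.

\begin{lem}\label{lem:boundary}
Let $Y$ be smooth and projective over $W$, of relative dimension at least $3$. Let $E=\bigcup_iE_i$ be a relative simple normal crossings divisor such that $E_0$ and $E_\C$ are supports of effective ample divisors. A cover $T$ of $Y_\C$ has good reduction if its restriction to each component $E_{i,\C}$ does.
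\end{lem}

\begin{proof}
Choose a model over $E_i$ of each restriction. The double and triple intersections of the $E_i$ are smooth and proper over $W$. By full faithfulness, the gluing isomorphisms of $T$ extend over the double intersections and satisfy the cocycle condition. By (G3), the models glue to a cover $S$ of $E$ with $S_\C\cong T|_{E_\C}$.

By (G4), $S_0$ extends to a cover of $Y_0$. By (G1), this lifts to a cover $\mcal T$ of $Y$, and $\mcal T|_E\cong S$. Now $\mcal T_\C$ and $T$ agree on $E_\C$. They are isomorphic by (G4) over $\C$.
\end{proof}

\subsection{A Kummer cover}

Let $Y_n$ be the normalization of $\Ubar_{n,W}$ in the field obtained by adjoining $N$-th roots of all ratios $(z_i-z_j)/(z_k-z_l)$. These ratios are units on $U_n$, and their classes generate $H^1(U_n(\C);\Z)$. So over $U_n$ we obtain the Galois cover with group $H_1(U_n(\C);\Z/N)$.

Permutations and forgetful maps pull ratios back to ratios. Hence every permutation in $S_n$ lifts to an automorphism of $Y_n$ over $W$, and the forgetful maps lift to morphisms $Y_n\to Y_a$ and $Y_n\to Y_b$.

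\begin{lem}\label{lem:kummer}
The scheme $Y_n$ is smooth and projective over $W$. The reduced preimage $E$ of the boundary is a relative simple normal crossings divisor, with ramification index $N$ along each component. On each geometric fiber it is the support of an effective ample divisor.
\end{lem}

\begin{proof}
Fix a geometric point of $\Ubar_{n,W}$, and consider the family of sets $I$ such that $D_I$ passes through it. For each member $I$, choose $i,j\in I$ which do not lie in a common smaller member. Choose also $k\notin I$ lying in every larger member. The ratio
\[t_I=\frac{z_i-z_j}{z_i-z_k}\]
has order $1$ along $D_I$ and order $0$ along the other divisors of the family. So the $t_I$ are local equations for these divisors, and they extend to a system of \'etale coordinates over $W$.

Every ratio is locally a Laurent monomial in the $t_I$ times a unit, and units have $N$-th roots \'etale locally. Thus each branch of $Y_n$ is \'etale locally obtained by adjoining the $t_I^{1/N}$. This proves the local assertions. Projectivity and ampleness follow because $Y_n\to\Ubar_{n,W}$ is finite.
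\end{proof}

\section{Good Reduction and Rotations}
\label{Reduction_Sec}

Fix a braided abelian category $\mcal B$ with finite monodromy and a good prime $p$. We apply Section \ref{Geometry_Sec} with the integer $N$ of $\mcal B$.

\subsection{The braid covers}

Let $H_n$ be the group of braids in $K_n\langle\tau_n\rangle$ whose class in $H_1(U_n(\C);\Z/N)$ vanishes. It is normal of finite index in $B_n$. It contains $\tau_n$, and by Lemma \ref{lem:quotients} it contains every $\tau_I^N$.

The group $H_n$ defines a connected Galois cover of $Y_{n,\C}\setminus E_\C$. The meridians of $E_\C$ are conjugates of the $\tau_I^N$, so they have trivial monodromy. The cover therefore extends to a cover
\[T_n\longrightarrow Y_{n,\C}.\]
Its Galois group embeds in $P_n/K_n\langle\tau_n\rangle$.

\begin{thm}\label{thm:goodreduction}
For every $n\geq2$, the cover $T_n\to Y_{n,\C}$ has good reduction.
\end{thm}

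\begin{proof}
For $n\leq4$ the Galois group has order prime to $p$ by Lemma \ref{lem:quotients}, and (G2) applies. Let $n\geq5$, and suppose that $T_m$ has a model $\mcal T_m\to Y_m$ for each $m<n$. By Lemmas \ref{lem:boundary} and \ref{lem:kummer}, it suffices to prove good reduction over each component $E'$ of $E$.

Let $E'$ lie over $D_I\cong\Ubar_a\times\Ubar_b$, and note that $a,b<n$. Put
\[Y'=Y_n\times_{Y_a\times Y_b}(\mcal T_a\times\mcal T_b),\qquad E''=E'\times_{Y_n}Y'.\]
Then $E''\to E'$ is a surjective cover of smooth proper $W$-schemes. So it is enough to show that the monodromy of $T_n$ on each component of $E''_\C$ has order prime to $p$.

Take a loop in $E''(\C)$. Move it off the other boundary components, and then push it off $E''$ inside $Y'(\C)$. This does not change its monodromy in $T_n$. Its image in $U_n(\C)$ is represented, up to conjugation, by a braid $\beta\circ_i\alpha$. By the definition of $Y'$, its images in $U_a$ and $U_b$ lift to closed loops in $T_a$ and $T_b$. Therefore
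\[\alpha\in K_a\tau_a^{u},\qquad \beta\in K_b\tau_b^{v}\]
for some integers $u$ and $v$. Lemma \ref{lem:quotients}(1) and \eqref{eq:twist} give
\[\beta\circ_i\alpha\in K_n\,\tau_n^{v}\,\tau_I^{u-v}.\]
Thus the monodromy of every loop has order dividing $N$. A finite group of exponent dividing $N$ has order prime to $p$.
\end{proof}

Let $\mcal T_n\to Y_n$ be the model of $T_n$. For $n\geq3$, the finite group $\Pi_n=B_n/H_n$ acts on $T_n$, covering the action of $S_n$ on $\Ubar_n$. Each of its elements covers an automorphism of $Y_n$ defined over $W$. By full faithfulness, the action extends to $\mcal T_n$.

The subgroup $\Pi_n^0=P_n/H_n$ is the Galois group of the finite morphism of normal schemes $\mcal T_n\to\Ubar_{n,W}$. Hence it acts transitively on geometric fibers.

\begin{lem}\label{lem:fixedpoints}
Let $x,x'\in\Ubar_n(\C)$ have the same reduction. Let $g,g'\in\Pi_n$ be elements of order $p$ with the same image in $S_n$. If $g$ fixes a point of $T_n$ over $x$ and $g'$ fixes a point over $x'$, then $g$ and $g'$ are conjugate.
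\end{lem}

\begin{proof}
The two fixed points reduce to points $y,y'\in\mcal T_n(\Fbar_p)$ in the same fiber over $\Ubar_n$. After conjugating $g'$ by an element of $\Pi_n^0$, we may assume that $y=y'$.

Let $A$ be the stabilizer of $y$ in $\Pi_n^0$. Since $\mcal T_n\to Y_n$ is \'etale, its Galois group acts freely. So $A$ embeds in $H_1(U_n(\C);\Z/N)$ and has order prime to $p$. Now $g$ normalizes $A$ and $g'\in Ag$, so Lemma \ref{lem:sylow} applies.
\end{proof}

\subsection{\texorpdfstring{Rotations of order $p$}{Rotations of order p}}

Choose an integer $e$ with $e\equiv1\pmod p$ and $e\equiv0\pmod N$, and put
\[r=\delta_p^{\,e}\in B_p.\]
Its permutation is a $p$-cycle, and $r^p=\tau_p^e\in K_p$. So the image of $r$ in $Q_p$ has order $p$. This image does not depend on $e$.

\begin{thm}\label{thm:conjugacy}
Let $p$ be a good prime.
\begin{enumerate}
\item The braids $r$ and $r^a$ are conjugate in $Q_p$ for every $a$ prime to $p$.
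\item The braids $r^{(2)}$ and $r\otimes r$ are conjugate in $Q_{2p}$.
\end{enumerate}
\end{thm}

\begin{proof}
We begin with two observations. First, the group $Q_n/\langle\tau_n\rangle$ is a quotient of $\Pi_n$, and $\tau_n$ has order prime to $p$ in $Q_n$. By Lemma \ref{lem:sylow}, two braids which have order $p$ in $Q_n$ and are conjugate in $\Pi_n$ are conjugate in $Q_n$.

Second, suppose that $s\in S_n$ fixes $x\in\Ubar_n(\C)$. Consider a path of ordered configurations from $z$ to $sz$ whose image in $\Ubar_n(\C)$ stays in a sufficiently small $s$-invariant neighborhood of $x$. Lift it to the cover of configuration space defined by $H_n$. The element of $\Pi_n$ carrying the initial point of the lift to its final point lies over $s$, and is conjugate to the braid of the path. It preserves a component of the preimage of the neighborhood in $T_n$. Hence it fixes the unique point over $x$ in that component.

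Put $\zeta=\exp(2\pi i/p)$. The affine transformation $z\mapsto(z-1)/(\zeta-1)$ sends $\zeta^j$ to
\begin{equation}\label{eq:AS}
w_j=1+\zeta+\cdots+\zeta^{j-1},\qquad\text{which reduces to } j\in\F_p.
\end{equation}

(1) Rotating the configuration $x=(\zeta^j)_{j\in\Z/p}$ through the angle $2\pi/p$ gives a braid conjugate to $\delta_p$. This path is constant in $U_p$. So a conjugate $g$ of $r$ fixes a point of $T_p$ over $x$, and also fixes its reduction $y$.

By \eqref{eq:AS}, $x$ reduces to the configuration $\bar x=(j)_{j\in\Z/p}$ in the open part $U_p(\Fbar_p)$. There $\Pi_p^0$ acts simply transitively on the fiber. So the stabilizer of $y$ in $\Pi_p$ maps isomorphically onto the stabilizer of $\bar x$ in $S_p$. The latter contains all permutations $j\mapsto aj+b$. The element $g$ maps to a nontrivial translation, and is therefore conjugate to $g^a$.

(2) Label $2p$ points by pairs $(j,c)$ with $j\in\Z/p$ and $c\in\{1,2\}$. Let $s$ be the permutation shifting $j$ by one. It fixes the two points
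\[x=(c\,\zeta^j)_{j,c},\qquad x'=\lim_{u\to0}\,(c+u\,\zeta^j)_{j,c}\]
of $\Ubar_{2p}(\C)$. The first consists of two concentric regular $p$-gons. The second is a stable curve with two tails, attached at $1$ and $2$, each carrying a regular $p$-gon.

Modulo $p$, the points $c\,\zeta^j$ collide at $c$. They are separated by the coordinate $(z/c-1)/(\zeta-1)$, in which they are the $w_j$. So by \eqref{eq:AS}, the points $x$ and $x'$ have the same reduction. It is the curve with tails at $1$ and $2$ on which the point $(j,c)$ has coordinate $j$ on the tail at $c$.

Let $\kappa$ be the braid obtained by rotating the whole configuration $x$ through $2\pi/p$. This path is constant in $U_{2p}$, and $\kappa^p=\tau_{2p}$. Next, take $u$ small and rotate it through $2\pi/p$. This path stays near $x'$, and its braid is conjugate to $\delta_p\otimes\delta_p$. Both paths induce the permutation $s$.

The braids $\kappa^e$ and $r\otimes r$ have order $p$ in both $\Pi_{2p}$ and $Q_{2p}$. By Lemma \ref{lem:fixedpoints} and our two observations, they are conjugate in $Q_{2p}$.

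It remains to compare $\kappa^e$ with $r^{(2)}$. Shrink the outer polygon of $x$ until its radius is close to $1$. This does not change the conjugacy class of $\kappa$. The points now form $p$ close pairs which move as the vertices of a regular $p$-gon, and inner points go to inner points. Hence $\kappa$ is conjugate in $B_{2p}$ to $\gamma\,\delta_p^{(2)}$, for some $\gamma$ in the group generated by $\sigma_1^2,\sigma_3^2,\dots,\sigma_{2p-1}^2$.

Let $A\subset Q_{2p}$ be the image of this group. It is abelian of exponent dividing $N$, and is normalized by $\delta_p^{(2)}$. Thus $(\gamma\,\delta_p^{(2)})^e\in A\,r^{(2)}$. This element has order $p$, and so does $r^{(2)}$ by Lemma \ref{lem:quotients}(1). They are conjugate by Lemma \ref{lem:sylow}.
\end{proof}

\section{Adams Operations}
\label{Adams_Sec}

We keep the notation of Section \ref{Reduction_Sec} and choose a primitive $p$-th root of unity $\xi\in\Bbbk$. An object $V$ with an action of $\Z/p$ decomposes as $\bigoplus_{j\in\Z/p}V_j$, where the generator acts on $V_j$ by $\xi^j$. Put
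\[\tr(V)=\sum_j\zeta^j[V_j]\in\Gr(\mcal B)\otimes\Z[\zeta].\]
This is additive on equivariant exact sequences and multiplicative on tensor products. It vanishes if $V$ is a direct sum whose summands are permuted freely, since then all the $V_j$ are isomorphic.

For every object $X$, the braid $r$ defines an action of $\Z/p$ on $X^{\otimes p}$.

\begin{thm}\label{thm:adams}
Let $\mcal B$ be a braided abelian category with finite monodromy, and let $p$ be a good prime.
\begin{enumerate}
\item There are isomorphisms $(X^{\otimes p})_j\cong(X^{\otimes p})_1$ for all $j\neq0$.
\item There is a $\Z/p$-equivariant isomorphism $(X\otimes Y)^{\otimes p}\cong X^{\otimes p}\otimes Y^{\otimes p}$, natural in $X$ and $Y$.
\item The formula
\[\psi^p[X]=[(X^{\otimes p})_0]-[(X^{\otimes p})_1]\]
defines a ring endomorphism of $\Gr(\mcal B)$, and $\psi^p(x)-x^p\in p\Gr(\mcal B)$ for all $x$.
\end{enumerate}
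\end{thm}

\begin{proof}
By Theorem \ref{thm:conjugacy}(1), the automorphisms $r$ and $r^a$ of $X^{\otimes p}$ are conjugate. This gives (1).

By Theorem \ref{thm:conjugacy}(2), there is a braid $h$ with $hr^{(2)}h^{-1}=r\otimes r$ in $Q_{2p}$. The permutation of $r^{(2)}$ has two cycles, formed by the odd and by the even strands. So $h$ takes the odd strands either to the first $p$ positions or to the last $p$. In the second case, compose $h$ with the braid exchanging the two blocks of $p$ strands, which commutes with $r\otimes r$.

Now $h$ defines a natural isomorphism $(X\otimes Y)^{\otimes p}\to X^{\otimes p}\otimes Y^{\otimes p}$. The action of $r$ on its source is the action of $r^{(2)}$, so this isomorphism is equivariant. This gives (2).

By (1), $\psi^p[X]=\tr(X^{\otimes p})$. Given an exact sequence $0\to X'\to X\to X''\to0$, filter $X^{\otimes p}$ by the number of factors lying in $X'$. The braid $r$ preserves this filtration by naturality. The associated graded object is the sum of all words of length $p$ in $X'$ and $X''$, and $r$ permutes the mixed words freely. Hence
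\[\tr(X^{\otimes p})=\tr(X'^{\otimes p})+\tr(X''^{\otimes p}),\]
and $\psi^p$ is a well-defined additive map. It is multiplicative by (2), and $\psi^p[\one]=[\one]$.

Finally, (1) gives $[X]^p=\psi^p[X]+p\,[(X^{\otimes p})_1]$. Since $\Gr(\mcal B)$ is commutative, the map $x\mapsto x^p$ is additive modulo $p$. So the congruence holds for all $x$.
\end{proof}

\begin{cor}\label{cor:adams}
Let $\mcal B$ be a braided finite tensor category over any algebraically closed field. For all but finitely many primes $p$, there is a ring endomorphism $\psi^p$ of $\Gr(\mcal B)$ with $\psi^p(x)\equiv x^p\pmod p$ for all $x$.
\end{cor}

\begin{proof}
Apply Theorem \ref{thm:adams} to the category $\mcal B'$ of Lemma \ref{lem:specialize}. It has finite monodromy by Lemma \ref{lem:finite}.
\end{proof}

\section{Cyclotomicity and the Drinfeld Center}
\label{Center_Sec}

We first treat braided categories, and then pass to arbitrary finite tensor categories through their centers.

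\begin{thm}\label{thm:braided}
Let $\mcal B$ be a braided finite tensor category over $\Bbbk$. Every ring homomorphism $\Gr(\mcal B)\to\C$ takes its values in the cyclotomic integers.
\end{thm}

\begin{proof}
The ring $\Gr(\mcal B)$ is free of finite rank over $\Z$. So the set $S$ of such homomorphisms is finite, and their values are algebraic integers. These values generate a finite Galois extension $F$ of $\Q$, and $\Gal(F/\Q)$ acts faithfully on $S$.

Discard the finitely many primes $p$ for which Corollary \ref{cor:adams} does not apply, for which $p$ ramifies in $F$, or for which two distinct elements of $S$ are congruent modulo a prime over $p$. Let $\mathfrak p$ be a prime of $F$ over one of the remaining primes, with Frobenius element $\phi_{\mathfrak p}$. For $\chi\in S$ and $x\in\Gr(\mcal B)$ we have
\[\chi(\psi^p(x))\equiv\chi(x)^p\equiv\phi_{\mathfrak p}(\chi(x))\pmod{\mathfrak p}.\]
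Both $\chi\circ\psi^p$ and $\phi_{\mathfrak p}\circ\chi$ belong to $S$, so they are equal.

Precomposition with $\psi^p$ commutes with the Galois action on $S$. Hence $\phi_{\mathfrak p}$ is central in $\Gal(F/\Q)$. By the Chebotarev density theorem, every element of this group is such a Frobenius element. So $F$ is abelian over $\Q$, and the Kronecker-Weber theorem completes the proof.
\end{proof}

Let $\mcal C$ be a finite tensor category. Its Drinfeld center $\mcal Z(\mcal C)$ is a braided finite tensor category, and the forgetful functor $\mcal U:\mcal Z(\mcal C)\to\mcal C$ is a surjective tensor functor \cite[Section 7.13]{EGNO}. Let $\mcal R$ be its right adjoint.

\begin{thm}\label{thm:main}
Let $\mcal C$ be a finite tensor category over an algebraically closed field of any characteristic. Then $\FPdim(X)$ is a cyclotomic integer for every object $X$, and so is $\FPdim(\mcal C)$.
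\end{thm}

\begin{proof}
The Frobenius-Perron dimension is a ring homomorphism $\Gr(\mcal Z(\mcal C))\to\C$. Its values are cyclotomic by Theorem \ref{thm:braided}. By \cite[Lemma 6.2.4]{EGNO},
\[\FPdim(\mcal R(X))=\frac{\FPdim(\mcal Z(\mcal C))}{\FPdim(\mcal C)}\,\FPdim(X).\]
Hence the algebraic integer $\FPdim(X)$ equals $\FPdim(\mcal R(X))/\FPdim(\mcal R(\one))$, which lies in a cyclotomic field. The number $\FPdim(\mcal C)$ is a sum of products of dimensions of objects.
\end{proof}

\begin{cor}
If $X$ is an object of a finite tensor category with $2<\FPdim(X)<76/33$, then $\FPdim(X)$ is one of
\[\frac{\sqrt7+\sqrt3}{2},\qquad\sqrt5,\qquad1+2\cos\frac{2\pi}{7},\qquad\frac{1+\sqrt5}{\sqrt2},\qquad\frac{1+\sqrt{13}}{2}.\]
\end{cor}

\begin{proof}
By \cite{CMS}, these are the only real cyclotomic integers in this interval which are maximal in absolute value among their conjugates. A Frobenius-Perron dimension has this maximality property.
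\end{proof}

The next statement extends \cite[Theorem 8.51]{ENO} to all characteristics. It includes fusion categories of global dimension zero, whose centers are not semisimple.

\begin{thm}\label{thm:fusion}
Let $\mcal C$ be a fusion category over $\Bbbk$. Every irreducible complex representation $\rho$ of $\Gr(\mcal C)$ is defined over a cyclotomic field.
\end{thm}

\begin{proof}
For $V\in\mcal Z(\mcal C)$, the class $[\mcal U(V)]$ is central, so it acts in $\rho$ by a scalar $\chi(V)$. These scalars are cyclotomic by Theorem \ref{thm:braided}.

The object $\mcal U\mcal R(X)$ is the end of $Y\otimes X\otimes Y^*$. Since $\mcal C$ is semisimple, this is the direct sum over simple $Y$. The classes $[Y]$ and $[Y^*]$ form dual bases of the semisimple symmetric algebra $\Gr(\mcal C)\otimes\C$. The Schur orthogonality relations therefore give
\[\sum_Y\rho(Y)\rho(X)\rho(Y^*)=f_\rho\,\tr(\rho(X))\,\Id,\]
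where $f_\rho\neq0$ does not depend on $X$. It follows that
\[\tr(\rho(X))=\dim(\rho)\,\frac{\chi(\mcal R(X))}{\chi(\mcal R(\one))}.\]
So the simple factor of $\Gr(\mcal C)\otimes\Q$ corresponding to $\rho$ has its center in a cyclotomic field. By class field theory, a central simple algebra over a number field is split by adjoining a root of unity.
\end{proof}

\section{Relationship with the Chromatic Invariants}
\label{Chromatic_Sec}

Let $\mcal C$ be a unimodular finite chromatic category over $\Bbbk$, as in \cite{BCG}. Its center is a modular category, not necessarily semisimple, and defines a renormalized Reshetikhin-Turaev theory \cite{DGGPR}.

Consider a surface of genus $g$ with marked points colored by objects of $\mcal Z(\mcal C)$, at least one of which is projective. Keep the colors fixed, and let $d(g)$ be the dimension of its state space. In the semisimple case over $\C$, the Verlinde formula expresses $d(g)$ as a combination of $g$-th powers of cyclotomic integers. This persists in general, with polynomial coefficients.

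\begin{cor}
There are cyclotomic integers $\lambda_1,\dots,\lambda_m$, depending only on $\mcal C$, and polynomials $f_1,\dots,f_m$ with coefficients in a cyclotomic field, such that for all sufficiently large $g$,
\[d(g)=\sum_if_i(g)\,\lambda_i^{\,g}.\]
\end{cor}

\begin{proof}
Let $P$ be the tensor product of the colors, and let $\mcal L\cong\mcal L^*$ be the coend of $\mcal Z(\mcal C)$. By \cite{DGGPR}, $d(g)=\dim\Hom(P,\mcal L^{\otimes g})$. As $P$ is projective, this is an integral linear function of $[\mcal L]^g\in\Gr(\mcal Z(\mcal C))$. The eigenvalues of multiplication by $[\mcal L]$ are values of characters of this commutative ring. They are cyclotomic by Theorem \ref{thm:braided}, and the Jordan decomposition gives the formula.
\end{proof}

Now suppose that $\Bbbk=\Fbar_\ell$ and that $p$ is good for $\mcal Z(\mcal C)$. Let $\Zex(M,\Gamma)$ be the invariant of \cite{BCG}, where $\Gamma$ is an admissible $\mcal Z(\mcal C)$-colored graph in a closed connected oriented 3-manifold $M$. For a framed knot $K$ disjoint from $\Gamma$, let $K^{r}$ be its satellite whose pattern is the closure of $r$ with the blackboard framing. We write colors as subscripts. The Adams operation is realized by this cabling, and the cabling commutes with doubling.

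\begin{cor}
Let $K'$ be a parallel copy of $K$. For all $X,Y\in\mcal Z(\mcal C)$,
\begin{align*}
\Zex(M,\Gamma\cup K^r_X)&=\Zex(M,\Gamma\cup K_{(X^{\otimes p})_0})-\Zex(M,\Gamma\cup K_{(X^{\otimes p})_1}),\\
\Zex(M,\Gamma\cup K^r_{X\otimes Y})&=\Zex(M,\Gamma\cup K^r_X\cup (K')^r_Y).
\end{align*}
\end{cor}

\begin{proof}
The knot $K^r_X$ is skein equivalent to $K$ colored by $X^{\otimes p}$, with one coupon colored by $r$. Decompose the coupon into eigenobjects and apply Theorem \ref{thm:adams}(1) to obtain the first identity. For the second, insert the isomorphism of Theorem \ref{thm:adams}(2) and its inverse, and slide one of them around $K$.
\end{proof}

\section{Hilbert Series of Graded Hopf Algebras}
\label{Hilbert_Sec}

For a finite-dimensional $\Z$-graded vector space $V$, write $\dim_tV=\sum_i(\dim V_i)\,t^i$.

\begin{thm}\label{thm:hilbert}
Let $H=\bigoplus_{i\geq0}H_i$ be a finite-dimensional graded Hopf algebra over any field. Then $\dim_tH$ is $\dim H_0$ times a product of cyclotomic polynomials.
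\end{thm}

\begin{proof}
The structure constants of $H$ in a homogeneous basis generate a finitely generated ring. Reducing modulo a maximal ideal does not change $\dim_tH$, so we may assume that the field is $\Fbar_\ell$.

Let $R$ be the subalgebra of coinvariants of the projection $H\to H_0$. It is graded with $R_0=\Fbar_\ell$, and multiplication $R\otimes H_0\to H$ is bijective \cite{Radford}. So $\dim_tH=\dim H_0\cdot\dim_tR$. The polynomial $\dim_tR$ has nonnegative integer coefficients and constant term $1$. It suffices to show that its roots are roots of unity.

Grade the Drinfeld double $D$ of $H$ by placing $H_i^*$ in degree $-i$. The canonical $R$-matrix has degree zero, so the finite-dimensional graded $D$-modules form a braided abelian category $\mcal B$. Forgetting the grading is a faithful braided functor, so $\mcal B$ has finite monodromy by Lemma \ref{lem:finite}.

Let $t\in\Gr(\mcal B)$ be the class of the trivial module in degree one, and put $\Lambda=\Z[t^{\pm1}]$. Then $\dim_t:\Gr(\mcal B)\to\Lambda$ is a homomorphism of $\Lambda$-algebras, and $\psi^p(t)=t^p$ for every good prime $p$. Every simple object of $\mcal B$ is a shift of a graded composition factor of $D$. So $\Gr(\mcal B)$ is spanned over $\Lambda$ by finitely many elements $x_1,\dots,x_m$.

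We claim that for all sufficiently large $p$ and all $x\in\Gr(\mcal B)$,
\begin{equation}\label{eq:graded}
\dim_t\psi^p(x)=(\dim_tx)(t^p).
\end{equation}
Each $x_i$ is integral over $\Lambda$. Let $f_i(t,y)\in\Lambda[y]$ be the monic square-free part of a monic polynomial annihilating $x_i$, so that $f_i(t,x_i)$ is nilpotent. Choose a good prime $p$ modulo which the discriminants of the $f_i$ are nonzero.

For $x=x_i$, both sides of \eqref{eq:graded} are roots of $f_i(t^p,y)$ in the domain $\Lambda$. Both are congruent to $(\dim_tx_i)^p$ modulo $p$. If they were distinct, then $f_i(t^p,y)$ would have a double root modulo $p$, contrary to the choice of $p$. So \eqref{eq:graded} holds for the $x_i$. It holds for $t$, and both sides are ring homomorphisms in $x$. This proves the claim.

Let $\mcal I\subset\Gr(\mcal B)$ be the subgroup spanned by the graded modules which are projective over $D$. Tensor powers and direct summands of such modules are again projective, so $\psi^p(\mcal I)\subseteq\mcal I$. Let $g(t)$ generate the ideal of $\Q[t^{\pm1}]$ generated by $\dim_t\mcal I$. It is nonzero because $[D]\in\mcal I$. Write $g=\sum_ja_j\dim_tu_j$, with $u_j\in\mcal I$ and $a_j\in\Q[t^{\pm1}]$. Then \eqref{eq:graded} gives
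\[g(t^p)=\sum_ja_j(t^p)\dim_t\psi^p(u_j),\]
so $g(t)$ divides $g(t^p)$. The finite set of nonzero roots of $g$ is thus stable under taking $p$-th powers, and so consists of roots of unity.

Finally, $D$ is free over $H$, and $H$ is free over $R$. So a graded module which is projective over $D$ is projective over $R$. It is then graded free over $R$, because $R$ is connected. Hence $\dim_tR$ divides every element of $\dim_t\mcal I$, and therefore divides $g$.
\end{proof}

\begin{cor}
Let $V$ be a Yetter-Drinfeld module over a finite-dimensional Hopf algebra, or over an arbitrary group. If the Nichols algebra of $V$ is finite-dimensional, then its Hilbert series is a product of cyclotomic polynomials.
\end{cor}

\begin{proof}
In the first case, apply Theorem \ref{thm:hilbert} to the bosonization.

In the second case, replace the group by the subgroup generated by the finite support of $V$. This does not change the braiding. The dimensions of the homogeneous components of the Nichols algebra are the ranks of the quantum symmetrizers, and once one component vanishes so do all later ones. So the Hilbert series is determined by finitely many ranks.

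Take the ring generated by the matrix entries of the group action in a homogeneous basis. Invert one nonzero minor of maximal size for each of these symmetrizers, and reduce modulo a maximal ideal. This preserves the Hilbert series. The group now acts through a finite quotient. Pushing the grading forward to this quotient does not change the braiding, and we are in the first case.
\end{proof}

\section{Discussion and Examples}
\label{Discussion_Sec}

\subsection{On the scope of the results}

The set of primes excluded in Corollary \ref{cor:adams} depends on a specialization, and we have not tried to make it minimal. Our argument gives no bound on the conductor in Theorem \ref{thm:main}. It concerns Grothendieck rings, and does not show that the invariant of an arbitrary colored graph is cyclotomic.

We have proved good reduction only in genus zero. In higher genus the boundary of the moduli space of stable curves does not in general support an ample divisor, so Lemma \ref{lem:boundary} is not available. We leave open whether Theorem \ref{thm:goodreduction} has an analogue for the mapping class group representations of the chromatic theory, uniformly in the genus.

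\subsection{Examples}

\begin{xmp}
Let $\mcal B$ be the category of representations of a finite group. Then $Q_n=S_n$ and $N=1$, and $r$ acts by a cyclic permutation of the factors. So $\psi^p$ is the usual Adams operation, which sends a Brauer character $\chi$ to $g\mapsto\chi(g^p)$.
\end{xmp}

\begin{xmp}
Consider the commutative fusion ring with basis $1,X,Y$ and relations
\[X^2=1+4X+2Y,\qquad XY=2X+Y,\qquad Y^2=1+X.\]
The Frobenius-Perron dimension of $Y$ is a root of $y^3-2y^2-2y+2$. This polynomial is irreducible with discriminant $148$, so its Galois group is $S_3$. By Theorem \ref{thm:main}, no finite tensor category has these fusion rules, whether semisimple or not, over an algebraically closed field of any characteristic.
\end{xmp}

\begin{xmp}
The Fomin-Kirillov algebra $\mcal E_n$ is a graded Hopf algebra in the category of Yetter-Drinfeld modules over $S_n$. For $n=3$ its Hilbert series is $(1+t)^2(1+t+t^2)$. Theorem \ref{thm:hilbert}, applied to the bosonization, shows that the Hilbert series of $\mcal E_n$ is a product of cyclotomic polynomials whenever $\mcal E_n$ is finite-dimensional. This does not require knowing that $\mcal E_n$ is a Nichols algebra.
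\end{xmp}

\end{document}
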